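# A mean value theorem for unipotent flows: automorphic functions and quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a linear Lie group whose Lie algebra is the sum of a copy of $\mathfrak{sl}(2,\mathbb R)$ and an irreducible complement of dimension $k+1\ge3$, and let $\Gamma$ be any lattice. We prove an analogue of Vinogradov's mean value theorem for the unipotent flow on $G/\Gamma$: ergodic integrals of derivatives along the highest weight vector have square-root cancellation in $L^{k(k+1)}$, and this exponent is sharp. For $G=\mathrm{SL}(3,\mathbb R)$ we deduce that a Maaß form, continued towards an extreme point of the crown domain, has essentially the same norm in $L^{20}$ as in $L^2$. The conjecture of Krötz and Stanton that would give this in $L^\infty$ is shown to be false. The same estimate yields a short proof of effective equidistribution with numerical exponents. In particular, if $Q$ is an irrational indefinite ternary form with algebraic coefficients, then $|Q(v)-\xi|\le |v|^{-1/325}$ has infinitely many integer solutions for every real $\xi$.

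## Introduction

Sarnak [Sa94] and Bernstein and Reznikov [BeRe99] discovered that products of Maaß forms can be estimated by continuing the forms into the complex domain. Krötz and Stanton [KrSt04] carried out this continuation for semisimple groups, on what is now called the crown. Their applications depend on the size of the continued form near the boundary. They conjectured that its invariant Sobolev norms, and hence its supremum, are bounded by its $L^2$ norm [KrSt04, Conjecture C and Remark 9.10].

For $\mathrm{SL}(3,\mathbb R)$ the extreme points of the crown are stabilized by conjugates of $H=\mathrm{SO}(2,1)$ (see [GiKr02]). We shall see that near such a point the continued form is an integral over a large ball in an $H$-orbit. The conjecture therefore asks for square-root cancellation along every $H$-orbit. This is a very strong quantitative form of Ratner's theorem [Ra91], in the case that contains the Oppenheim conjecture, and periodic orbits stand in its way. The aim of this paper is to find out how much of the cancellation survives.

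The answer has the shape of Vinogradov's mean value theorem. Suppose that $\mathfrak g=\mathfrak h\oplus\mathfrak r$, with $\mathfrak h\cong\mathfrak{sl}(2,\mathbb R)$ and $\mathfrak r$ irreducible of dimension $k+1$. Let $u_s$ be the unipotent flow of $H$, and let $Y_0\in\mathfrak r$ be a highest weight vector. Theorem 3.1 says that, for every lattice and every test function $\phi$,
$$\int_{G/\Gamma}\Big|\int_0^T (Y_0\phi)(u_sx)\,ds\Big|^q dx\ \ll\ T^\varepsilon\big(T^{q/2}+T^{q-k(k+1)/2}\big).$$
The second term is attained whenever there is a periodic $H$-orbit. For $\mathrm{SL}(3,\mathbb R)$ the critical exponent $k(k+1)$ is $20$. In Section 6 we deduce that the bound predicted by Krötz and Stanton holds in $L^{20}$, up to an arbitrarily small power. This gives the exact growth exponent of their weighted sum of triple products. We also disprove Conjecture C itself.

The underlying estimate controls individual orbits as well. A logarithmic rate in the Oppenheim conjecture is due to Lindenstrauss and Margulis [LiMa14]. Polynomial rates in Ratner's theorem were obtained for periodic orbits by Einsiedler, Margulis and Venkatesh [EMV09]. For general orbits in groups of absolute rank two, and for the Oppenheim conjecture, they were obtained by Lindenstrauss, Mohammadi, Wang and Yang [LMW22], [LMWY25]. The exponents in these papers are unspecified. Explicit rates are known for affine lattices [St15], for five or more variables [BGHM22], and for almost all ternary forms [GhKe18]; see also [La22] for the forms $x^2+y^2-\alpha z^2$.

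Here we obtain the rate $(\text{volume})^{-1/k(k+1)+\varepsilon}$ for periodic orbits in compact quotients (Theorem 4.2). We also obtain equidistribution in $\mathrm{SL}(3,\mathbb R)/\mathrm{SL}(3,\mathbb Z)$, and the Oppenheim conjecture, with numerical exponents (Theorem 5.3 and Corollary 5.4). We know of no earlier numerical exponent for general ternary forms. Unlike the exponent $k(k+1)$ above, these rates are surely not optimal.

The main input is the decoupling theorem of Bourgain, Demeter and Guth [BDG16]. It enters [LMWY25] indirectly, through the projection theorem of [GGW24]. We use it directly, to prove an inequality of Lasota–Yorke type in a Sobolev space transversal to the $H$-orbits. This one inequality replaces both the dimension bootstrap and the final equidistribution step of [LMWY25]. Deducing an essential spectral gap from a linearized action is a familiar idea; for an $L^2$ version see [DeDo25].

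Throughout, $\varepsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $G$, $\Gamma$, $\varepsilon$ and fixed parameters.

## 1. The linear model

Let $G$ be a connected linear Lie group with Lie algebra $\mathfrak g=\mathfrak h\oplus\mathfrak r$. Here $\mathfrak h$ is a subalgebra with basis $D,E,F$ satisfying
$$[D,E]=E,\qquad [D,F]=-F,\qquad [E,F]=2D,$$
and $\mathfrak r$ is an irreducible $\mathfrak h$-module of dimension $k+1\ge 3$. The principal $\mathfrak{sl}_2$ gives examples in $\mathrm{SL}(2,\mathbb C)$ and $\mathrm{SL}(2,\mathbb R)^2$ ($k=2$), in $\mathrm{SL}(3,\mathbb R)$ and $\mathrm{SU}(2,1)$ ($k=4$), in $\mathrm{Sp}(4,\mathbb R)$ ($k=6$), and in split $G_2$ ($k=10$). The groups $\mathrm{SL}(2,\mathbb R)\ltimes\mathbb R^{k+1}$ are also examples.

Let $H$ be the analytic subgroup with Lie algebra $\mathfrak h$, and put
$$p=k(k+1),\qquad a_T=\exp((\log T)D),\qquad u_r=\exp(rE).$$
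Thus $a_Tu_r=u_{Tr}a_T$. Choose a basis $Y_0,\dots,Y_k$ of $\mathfrak r$ with $[D,Y_j]=(k/2-j)Y_j$ and $[E,Y_j]=jY_{j-1}$.

For a function $g$ on $\mathfrak r$ and $h\in H$ we write $g\circ h$ for $g\circ\mathrm{Ad}(h)$. This operation preserves $L^p$ norms. In the coordinates $\xi_j=\xi(Y_j)$ on $\mathfrak r^*$, composition with $a_Tu_r$ moves the frequency $\xi$ to $\xi'$, where
$$\xi'_j=T^{k/2}\sum_{i\le j}\binom ji r^{j-i}T^{-i}\xi_i .\tag{1.1}$$

For $0<\sigma<p$ and $g\in L^p(\mathfrak r)$ set
$$[g]_\sigma^p=\iint\frac{|g(Y)-g(Y')|^p}{|Y-Y'|^{k+1+\sigma}}\,dY\,dY'.$$
Let $P_\lambda$, $\lambda\in2^{\mathbb Z}$, be the Littlewood–Paley projections. The standard description of Besov spaces [Tr83] gives
$$[g]_\sigma^p\asymp\sum_\lambda\lambda^\sigma\|P_\lambda g\|_p^p.\tag{1.2}$$

**Lemma 1.1.** *Fix $1\le d\le k$, a constant $C$, and a curve $\gamma(r)=(b_1r,\dots,b_dr^d)$ with all $b_j\neq0$. Let $\ell$ be a power of $2$. For $0\le i<\ell$ let $g_i\in L^p(\mathbb R^{k+1})$ have Fourier support in*
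$$\Big\{\gamma(i/\ell)+\sum_{b=1}^d t_b\gamma^{(b)}(i/\ell):\ |t_b|\le C\ell^{-b}\Big\}\times\mathbb R^{k+1-d}.$$
*Then*
$$\Big\|\frac1\ell\sum_i g_i\Big\|_p^p\ll\ell^{\,\varepsilon-d(d+1)/2}\cdot\frac1\ell\sum_i\|g_i\|_p^p.$$

*Proof.* Put $q=d(d+1)\le p$. For such Fourier supports, the decoupling theorem ([BDG16]; see [GLYZ21, Theorem 1.2 and Lemma 3.6]) states that $\|\sum g_i\|_q\ll\ell^\varepsilon(\sum\|g_i\|_q^2)^{1/2}$. The extra variables are handled by Fubini's theorem and Minkowski's inequality.

Let $\Pi_i$ be a smooth multiplier equal to $1$ on the $i$-th box and supported in its double. Give the index set its uniform probability measure. The operator $(g_i)\mapsto\ell^{-1}\sum\Pi_ig_i$ has norm $O(\ell^{\varepsilon-1/2})$ on $L^q$ and $O(1)$ on $L^\infty$. Now interpolate. ∎

Put
$$\beta(\sigma)=\tfrac k2(\sigma-k-1).$$
The point of the next result is that $\beta(\sigma)<0$ for every $\sigma$ below $k+1$, which is the threshold for Sobolev embedding.

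**Proposition 1.2.** *Let $k\le\sigma<p$ and $\varepsilon>0$. There are a constant $C$ and arbitrarily large integers $K$ such that, with $h_i=a_Ku_{i/K}$,*
$$\Big[\frac1K\sum_{|i|\le K}g_i\circ h_i\Big]_\sigma^p\le CK^{\beta(\sigma)+\varepsilon}\cdot\frac1K\sum_{|i|\le K}[g_i]_\sigma^p$$
*for all $g_i\in L^p(\mathfrak r)$.*

*Proof.* Since $h_{i\pm K}=h_iu_{\pm1}$, we may restrict the sum to $0\le i<K$. Call the resulting average $\mathcal Ag$. It changes the size of a frequency by a factor at most $O(K^{k/2})$ in either direction. By (1.2),
$$[\mathcal Ag]_\sigma^p\ll(\log K)^p\sum_\lambda[\mathcal AP_\lambda g]_\sigma^p.$$
As $\mathcal A$ commutes with dilations, it suffices to prove
$$[\mathcal Ag]_\sigma^p\ll K^{\beta(\sigma)+\varepsilon}\cdot\frac1K\sum_i\|g_i\|_p^p\tag{1.3}$$
when all the $g_i$ have frequencies $|\xi|\asymp1$.

Take $K=\ell^n$, where $n$ is large and fixed and $\ell$ is a power of $2$. We can afford to lose $\ell^{O(1)}$, provided the exponent does not depend on $n$. Use a partition of unity by products of one-variable bump functions, with $O((\ell^k\log K)^{k+1})$ terms. This reduces us to the case where all frequencies lie in a single box
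$$|\xi_j-c_j|\le\ell^{-k}|c_j|+K^{-2k}\qquad(0\le j\le k),\qquad |c|\asymp1.$$

We perform the average in $n$ steps. Put $g_j^{(0)}=g_j$ and
$$g_j^{(t+1)}=\frac1\ell\sum_{0\le i<\ell}g^{(t)}_{i+\ell j}\circ(a_\ell u_{i/\ell}).$$
By induction,
$$g_j^{(t)}=\ell^{-t}\sum_{0\le i<\ell^t}g_{i+\ell^tj}\circ(a_{\ell^t}u_{i/\ell^t}),$$
so $g_0^{(n)}=\mathcal Ag$. Let $L_t$ be the mean of $\|g_j^{(t)}\|_p^p$ over $j$, and let $M_t=\max_i\ell^{-ti}|c_i|$. Both sequences are nonincreasing, and $K^{-k}\ll M_t\ll1$.

Call $t$ *regular* if one of the numbers $\ell^{-ti}|c_i|$, say the one with $i=m$, is at least $\ell^k$ times each of the others. The ratio of any two nonzero such numbers changes monotonically, by a factor at least $\ell$ per step. Hence all but $O_k(1)$ values of $t$ are regular.

Let $t$ be regular and put $d=k-m$. Then $M_{t+1}=\ell^{-m}M_t$. By (1.1), every frequency of $g_j^{(t)}$ has the form $\ell^{t(k/2-m)}c_m\zeta$, where
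$$\zeta_i=O(\ell^{-k})\quad(i<m),\qquad\zeta_m=1+O(\ell^{-k}),\qquad\zeta_i=O(1)\quad(i>m).$$
Composition with $a_\ell u_r$ moves $\zeta$ to $\ell^{k/2-m}\zeta'$, with $\zeta_j'=\sum_i\binom jir^{j-i}\ell^{m-i}\zeta_i$. Let $\gamma(r)=\big(\binom jm r^{j-m}\big)_{m<j\le k}$. Its $b$-th derivative is a constant multiple of $\big(\binom j{m+b}r^{j-m-b}\big)_j$. Therefore
$$(\zeta'_{m+1},\dots,\zeta'_k)=\gamma(r)+\sum_{b=1}^dO(\ell^{-b})\gamma^{(b)}(r)+O(\ell^{-d}).$$
The last term can be absorbed in the sum. Lemma 1.1 now gives $L_{t+1}\ll\ell^{\varepsilon-d(d+1)/2}L_t$, and this is trivially true for $d=0$ as well. Since $d(d+1)/2\ge p/2-km$, we obtain
$$L_{t+1}M_{t+1}^k\ll\ell^{\,\varepsilon-p/2}L_tM_t^k .$$

For the other values of $t$ the same inequality holds with an extra factor $\ell^{p/2}$. Hence $L_nM_n^k\ll\ell^{O(1)}K^{\varepsilon-p/2}L_0$. The frequencies of $\mathcal Ag$ are $O(K^{k/2}M_n)$. As $\sigma\ge k$, it follows that
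$$[\mathcal Ag]^p_\sigma\ll(K^{k/2}M_n)^\sigma L_n\ll\ell^{O(1)}K^{\varepsilon+\sigma k/2-p/2}L_0.$$
For $n$ large this is (1.3). ∎

Splitting into many short steps, so that perturbations become negligible, is in the spirit of Pramanik and Seeger [PrSe07].

## 2. Transversal Sobolev norms

Let $\Gamma<G$ be a lattice, and give $X=G/\Gamma$ its invariant probability measure. For a function $\Phi$ on $X$ we write $(\Phi\circ g)(x)=\Phi(gx)$ and $Z\Phi=\frac{d}{dt}\big|_{t=0}\Phi\circ\exp(tZ)$.

Scale the norm on $\mathfrak g$ so that the ball of radius $10$ is very small. For $Y,Y'\in\mathfrak r$ of norm at most $3$ we can then write
$$\exp(Y')\exp(-Y)=\exp(W)\exp(Z),\qquad W\in\mathfrak h,\ Z\in\mathfrak r.\tag{2.1}$$
Here $|W|\le|Y'-Y|$, and the map $Y'\mapsto Z$ is $2$-bi-Lipschitz and vanishes at $Y$.

*Transference.* In this subsection, functions on $X$ are bounded and have bounded continuous first derivatives. Define
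$$N_\sigma(\Phi)^p=\int_{Y\in\mathfrak r,\ |Y|\le1}\frac{\|\Phi\circ\exp Y-\Phi\|_p^p}{|Y|^{k+1+\sigma}}\,dY,\qquad\|\Phi\|_*=\sum_{Z\in\{1,D,E,F\}}\|Z\Phi\|_p.$$
For $x\in X$ let $\Phi_x(Y)=\Phi(\exp(Y)x)$, a function on $\mathfrak r$.

**Lemma 2.1.** *Let $\chi$ be a smooth function supported in the ball of radius $2$ in $\mathfrak r$. Put $I(\chi,\Phi)=\big(\int_X[\chi\Phi_x]_\sigma^p\,dx\big)^{1/p}$. Then*
$$C^{-1}\|\chi\|_pN_\sigma(\Phi)-C_\chi\|\Phi\|_*\le I(\chi,\Phi)\le C\|\chi\|_pN_\sigma(\Phi)+C_\chi\|\Phi\|_*,$$
*where $C$ does not depend on $\chi$.*

*Proof.* Write the difference of $\chi\Phi_x$ at $Y'$ and $Y$ as
$$\chi(Y)\big(\Phi_x(Y')-\Phi_x(Y)\big)+\big(\chi(Y')-\chi(Y)\big)\Phi_x(Y').$$
By invariance of the measure, the second term contributes $[\chi]_\sigma\|\Phi\|_p$. The part $|Y'-Y|>1$ of the first term contributes $O(\|\chi\|_p\|\Phi\|_p)$. For $|Y'-Y|\le1$, formula (2.1) gives
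$$\|\Phi_x(Y')-\Phi_x(Y)\|_{L^p(dx)}=\|\Phi\circ\exp Z-\Phi\|_p+O(|Y'-Y|\,\|\Phi\|_*).$$
The error contributes $O(\|\chi\|_p\|\Phi\|_*)$, because $\sigma<p$. In the main term, fix $Y$ and change variables from $Y'$ to $Z$. The inner integral is then comparable to $N_\sigma(\Phi)^p$, up to $O(\|\Phi\|_p^p)$. Integrating against $|\chi(Y)|^p$ finishes the proof. ∎

**Proposition 2.2.** *Let $\sigma,\varepsilon,K,h_i$ be as in Proposition 1.2, and let $\Phi=K^{-1}\sum_{|i|\le K}\Phi_i\circ h_i$. Then*
$$N_\sigma(\Phi)^p\le CK^{\beta(\sigma)+\varepsilon}\max_iN_\sigma(\Phi_i)^p+C_K\max_i\|\Phi_i\|_*^p,$$
*where $C$ does not depend on $K$.*

*Proof.* Choose $\chi\ne0$ with support so small that Lemma 2.1 applies to $\chi$ and to every $\chi_i=\chi\circ h_i^{-1}$. Since $h\exp Y=\exp(\mathrm{Ad}(h)Y)h$, we have the exact identity
$$\chi\Phi_x=\frac1K\sum_i\big(\chi_i\cdot(\Phi_i)_{h_ix}\big)\circ h_i.$$
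Apply Proposition 1.2 and integrate over $x$. This gives
$$I(\chi,\Phi)^p\le CK^{\beta(\sigma)+\varepsilon}\max_iI(\chi_i,\Phi_i)^p.$$
Now use Lemma 2.1 on both sides, noting that $\|\chi_i\|_p=\|\chi\|_p$. ∎

*Expanding horocycles.* For a smooth function $f$ on $\mathbb R\times X$ that vanishes for $|r|\ge1$, set
$$A_Tf(x)=\int f(r,a_Tu_rx)\,dr\qquad(T\ge1).$$
For $\Lambda\ge1$, let $\mathcal C_n(\Lambda)$ be the set of such $f$ satisfying
$$|\mathcal Df|\le1,\qquad|Y_j\mathcal Df|\le\Lambda$$
for all $j$ and all products $\mathcal D$ of at most $n$ of the operators $\partial_r,D,E,F$. We say that $f$ has mean zero if every $f(r,\cdot)$ does.

Call $\tau\in(0,1)$ *admissible* if
$$|\langle\phi\circ u_s,\phi'\rangle|\ll(1+|s|)^{-\tau}$$
whenever $\phi,\phi'$ have mean zero and are bounded by $1$ together with their first derivatives along $\mathfrak h$. By [CHH88], an admissible $\tau$ exists if $H$ has a spectral gap on $L_0^2(X)$. Every $\tau<1$ is admissible if this representation of $H$ is tempered.

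**Theorem 2.3.** *Let $k\le\sigma<p$ and $f\in\mathcal C_2(\Lambda)$. Suppose either that $\tau=0$, or that $\tau$ is admissible and $f$ has mean zero. Then*
$$\|A_Tf\|_*^p\ll T^{-\tau},\qquad N_\sigma(A_Tf)^p\ll T^\varepsilon\big(\Lambda^\sigma T^{\beta(\sigma)}+T^{-\tau}\big).$$

*Proof.* For $Z\in\{D,E,F\}$ write $\mathrm{Ad}(u_r)Z=\alpha_1E+\alpha_2D+\alpha_3F$, where the $\alpha_i$ are polynomials in $r$. The total $r$-derivative of $f(r,a_Tu_rx)$ is $\partial_rf+TEf$. Integration by parts therefore gives
$$ZA_Tf=A_Tf^Z,\qquad f^Z=-\partial_r(\alpha_1f)+\alpha_2Df+T^{-1}\alpha_3Ff.\tag{2.2}$$
If $f\in\mathcal C_n(\Lambda)$, then $f^Z$ is a bounded multiple of an element of $\mathcal C_{n-1}(\Lambda)$. It has mean zero if $f$ does. Expanding the square shows that $\|A_Tf\|_2^2$ and $\|A_Tf^Z\|_2^2$ are
$$\ll\int_{-1}^1\int_{-1}^1(1+T|r-r'|)^{-\tau}\,dr\,dr'\ll T^{-\tau}.$$
These functions are also bounded, so the first assertion follows.

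Let $b(T)$ be the supremum of $N_\sigma(A_Tf)^p$ over all $f$ allowed in the theorem. For $T\le K$, the differences in the definition of $N_\sigma$ are $O_K(\min(1,\Lambda|Y|))$. Hence $b(T)\ll_K\Lambda^\sigma$.

For $T>K$, choose $\omega\in C_c^\infty(-1,1)$ with $\sum_i\omega(r-i)=1$. Put $f_i(s,x)=\omega(s)f((i+s)/K,x)$. Then
$$A_Tf=\frac1K\sum_{|i|\le K}(A_{T/K}f_i)\circ h_i.$$
Up to a constant factor independent of $K$, the $f_i$ satisfy the same hypotheses as $f$. Proposition 2.2 gives
$$b(T)\le CK^{\beta(\sigma)+\varepsilon}\,b(T/K)+C_KT^{-\tau}.$$
Fix $K$ so large that $C\le K^\varepsilon$. Iteration yields
$$b(T)\ll\Lambda^\sigma T^{\beta(\sigma)+2\varepsilon}+\sum_{1\le K^j\le T}K^{j(\beta(\sigma)+2\varepsilon)}(T/K^j)^{-\tau},$$
which is the second assertion. ∎

## 3. The mean value theorem

We write $\|\cdot\|_{C^n}$ for the supremum of all derivatives of order at most $n$. An $H$-orbit is *periodic* if it is closed and carries an invariant probability measure.

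**Theorem 3.1.** *Let $\Gamma$ be any lattice in $G$, and let $T\ge1$.*

(i) *If $f$ is smooth on $\mathbb R\times X$ and vanishes for $|r|\geq1$, then for all $Y\in\mathfrak r$,*
$$\|YA_Tf\|_p\ll T^{(k-1)/2+\varepsilon}\,|Y|\,\|f\|_{C^3}.$$

(ii) *If $\phi$ is smooth on $X$ and $1\le q\le\infty$, then*
$$\Big\|\int_0^T(Y_0\phi)\circ u_s\,ds\Big\|_q\ll T^\varepsilon\big(T^{1/2}+T^{1-p/(2q)}\big)\|\phi\|_{C^3}.$$

(iii) *If $X$ contains a periodic $H$-orbit, there is a $\phi\in C_c^\infty(X)$ for which the left side of (ii) is $\gg T^{1-p/(2q)}$. Thus square-root cancellation holds exactly up to $q=k(k+1)$.*

*Proof.* (i) Normalize $\|f\|_{C^3}=1$. Put $\Phi=A_Tf$, $B=\max_{|Y|=1}\|Y\Phi\|_p$ and $t=T^{-k}$. Since $|Y^2\Phi|\ll T^k|Y|^2$, Taylor's formula gives
$$\|Y\Phi\|_p\le\|\Phi\circ\exp Y-\Phi\|_p+O(t)\qquad(|Y|\le t).$$
The left side is a seminorm in $Y$, so the mean of its $p$-th power over $|Y|\le t$ is $\gg(tB)^p$. Hence $(tB)^p\ll t^\sigma N_\sigma(\Phi)^p+t^p$. Apply Theorem 2.3 with $\tau=0$ and $\sigma$ close to $p$. As $\beta(p)=p(k-1)/2$, the claim follows.

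(ii) Let $w$ be smooth and supported in $[-1,1]$. Since $\mathrm{Ad}(a_Lu_r)Y_0=L^{k/2}Y_0$,
$$Y_0A_L(w\otimes\phi)(x)=L^{k/2-1}\int w(s/L)\,(Y_0\phi)(u_sa_Lx)\,ds.$$
By (i) and invariance of the measure,
$$\Big\|\int w(s/L)\,(Y_0\phi)\circ u_s\,ds\Big\|_p\ll L^{1/2+\varepsilon}\|w\|_{C^3}\|\phi\|_{C^3}.$$
Up to a function of bounded $L^1$ norm, the indicator of $[0,T]$ is a sum of $O(\log 2T)$ translates of weights $w(s/L)$ with $1\le L\le T$ and $\|w\|_{C^3}\ll1$. This proves (ii) for $q\le p$. For $q>p$, interpolate with the trivial bound in $L^\infty$.

(iii) Let $\mathcal O$ be the orbit and $\mu_{\mathcal O}$ its invariant probability measure. As $Y_0$ is transversal to $\mathcal O$, there is a $\phi\in C_c^\infty(X)$ with $\int Y_0\phi\,d\mu_{\mathcal O}=1$. The function $\Psi=\int_0^1(Y_0\phi)\circ(a_Tu_r)\,dr$ is bounded uniformly in $T$, and $\int\Psi\,d\mu_{\mathcal O}=1$. So $|\Psi|\ge\frac12$ on a set of $\mu_{\mathcal O}$-measure $\gg1$ inside a fixed compact part of $\mathcal O$.

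The derivatives of $\Psi$ along $\mathfrak r$ are $O(T^{k/2})$. Hence $|\Psi|\ge\frac14$ on a subset of $X$ of measure $\gg T^{-k(k+1)/2}$. Finally, the left side of (ii) equals $T\|\Psi\|_q$. ∎

*Remark 3.2.* Some restriction on the observable in (ii) is necessary, and mean zero is not enough. In $\mathrm{SL}(3,\mathbb R)/\mathrm{SL}(3,\mathbb Z)$, the lattices with a vector that stays short for time $T$ have measure $\gg T^{-3}$. So a mean zero function equal to a nonzero constant near infinity cannot have square-root cancellation beyond $L^6$.

## 4. Equidistribution

Let $B_H$ be the exponential of the unit ball of $\mathfrak h$. For $0<\rho\le1$ put
$$B(\rho)=B_H\exp\{Y\in\mathfrak r:|Y|\le\rho\}.$$
For a finite measure $\mu$ on $X$, let $\mu_x$ be its lift to $G$ under the covering $g\mapsto gx$. The quantity
$$\mu^*(\rho)=\sup_x\mu_x(B(\rho))$$
measures how much of $\mu$ can lie within distance $\rho$ of one local $H$-orbit.

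**Theorem 4.1.** *Let $\tau$ be admissible, and let $f\in\mathcal C_3(\Lambda)$ have mean zero. For every finite measure $\mu$, every $0<\rho\le1$ and every $T\ge1$,*
$$\int|A_Tf|^p\,d\mu\ll(\Lambda T)^\varepsilon\Lambda^{k+1}\Big(\mu^*(\rho)+\mu^*(1)\big(\Lambda\rho T^{k/2}\big)^{-2\tau/k}\Big).$$

*Proof.* Put $\Phi=A_Tf$. Fix $\chi\ge0$ as in Lemma 2.1, equal to $1$ on the unit ball, and define
$$g_x(Y)=\chi(Y)\sup_{h\in B_H}|\Phi(h\exp(Y)x)|.$$
Restrict $\mu_x$ to $B(1)$, and let $\nu_x$ be its image under $h\exp Y\mapsto Y$. By unfolding,
$$\int|\Phi|^pd\mu\asymp\int_X\int_{B(1)}|\Phi(gx)|^p\,d\mu_x(g)\,dx\le\int_X\|g_x\|^p_{L^p(\nu_x)}\,dx.\tag{4.1}$$

Since $p>3$, we have $W^{1,p}(B_H)\subset L^\infty(B_H)$. Apply this embedding to the function
$$h\mapsto\chi(Y)\Phi(h\exp(Y)x)-\chi(Y')\Phi(h\exp(Y')x).$$
Together with Lemma 2.1, formula (2.2) and Theorem 2.3, this gives, for $k\le\sigma<p$,
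$$\int_X[g_x]_\sigma^p\,dx\ll\sum_{Z\in\{1,D,E,F\}}\int_{B_H}I\big(\chi,(Z\Phi)\circ h\big)^p\,dh\ll T^\varepsilon\big(\Lambda^\sigma T^{\beta(\sigma)}+T^{-\tau}\big).\tag{4.2}$$

The measure $\nu_x$ has total mass at most $\mu^*(1)$. It gives mass $O(\mu^*(\rho))$ to each ball of radius $\rho$. Indeed, by (2.1), the part of $B(1)$ above such a ball is covered by $O(1)$ right translates of $B(\rho)$.

Next, $|P_\lambda g_x|^p$ is dominated by its convolution with a rapidly decreasing $L^1$-normalized bump of width $1/\lambda$. Hence, by (1.2),
$$\|P_\lambda g_x\|_{L^p(\nu_x)}^p\ll\lambda^{k+1-\sigma}[g_x]_\sigma^p\,\sup_Y\nu_x\{Y':|Y'-Y|\le1/\lambda\}.$$
For $\lambda\le1/\rho$ use $\sigma_1=k+1-2\tau/k$, and for $\lambda>1/\rho$ use $\sigma_2=k+1+\varepsilon$. The series $\sum P_\lambda g_x$ converges uniformly to $g_x$, because $g_x$ is Lipschitz with compact support. Summing two geometric series, we get
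$$\|g_x\|^p_{L^p(\nu_x)}\ll\mu^*(1)\rho^{-2\tau/k}[g_x]_{\sigma_1}^p+\mu^*(\rho)[g_x]_{\sigma_2}^p.$$
Insert this in (4.1) and use (4.2), noting that $\beta(\sigma_1)=-\tau$ and $\beta(\sigma_2)=k\varepsilon/2$. ∎

Thus, once a measure is spread over $N$ well separated local $H$-orbits, its expanded translates are equidistributed to within about $N^{-1/k(k+1)}$. No arithmetic property of $\Gamma$ has been used.

**Theorem 4.2.** *Suppose that $X$ is compact and that an admissible $\tau$ exists. If $\mathcal O$ is a periodic $H$-orbit of volume $V$, then for all smooth $\phi$,*
$$\Big|\int\phi\,d\mu_{\mathcal O}-\int_X\phi\Big|\ll V^{-\frac1{k(k+1)}+\varepsilon}\,\|\phi\|_{C^4}.$$

*Proof.* We separate the sheets of $\mathcal O$ by the usual Margulis function argument (cf. [MoOh23]). Put $\delta=1/(2k)$. For $y\in\mathcal O$ let $\omega(y)=\sum|Y|^{-\delta}$, the sum being over $Y\in\mathfrak r$ with $0<|Y|\le1$ and $\exp(Y)y\in\mathcal O$. This sum has $O(V)$ terms. It is bounded on $\mathcal O$, since $\mathcal O$ is a compact submanifold transversal to $\mathfrak r$.

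The $Y_0$-coordinate of $\mathrm{Ad}(a_Ku_r)Y$ is a polynomial in $r$ of degree at most $k$ and of norm $\asymp K^{k/2}|Y|$. For a large fixed $K$ we therefore have
$$\int_0^1|\mathrm{Ad}(a_Ku_r)Y|^{-\delta}dr\le\tfrac12|Y|^{-\delta}.$$
Every sufficiently short vector in the sum at $a_Ku_ry$ comes from a vector in the sum at $y$. Hence
$$\int_0^1\omega(a_Ku_ry)\,dr\le\tfrac12\omega(y)+O(V),$$
and so $\int\omega\,d\mu_{\mathcal O}\ll V$.

Let $\mu$ be the restriction of $\mu_{\mathcal O}$ to $\{\omega\le V^2\}$. The discarded mass is $O(1/V)$. Take $\rho=cV^{-4k}$ with $c$ small. By (2.1), a box $B(\rho)x$ that meets $\{\omega\le V^2\}$ contains only one sheet of $\mathcal O$. Thus $\mu^*(\rho)\ll1/V$, while $\mu^*(1)\ll1$.

Apply Theorem 4.1 to $f=w\otimes(\phi-\int\phi)$, where $\int w=1$, with $T$ a large fixed power of $V$. As $\mu_{\mathcal O}$ is $H$-invariant, Hölder's inequality gives the result. ∎

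## 5. Applications to quadratic forms

From now on $G=\mathrm{SL}(3,\mathbb R)$. Let
$$Q_0(y)=y_2^2-2y_1y_3=y^tJy,\qquad H=\mathrm{SO}(Q_0)^\circ .$$
Take $a_T=\mathrm{diag}(T,1,T^{-1})$ and $E=E_{12}+E_{23}$. The complement $\mathfrak r$ consists of the traceless $Q_0$-symmetric matrices. Thus $k=4$ and $p=20$.

In the decomposition $H=K_H\{a_T\}K_H$, with $K_H=H\cap\mathrm{SO}(3)$, Haar measure has bounded density with respect to $dT$. By [Oh02], the $\mathrm{SO}(3)$-finite matrix coefficients of $L^2_0(X)$ are $O(\|h\|^{-1+\varepsilon})$ on $H$. So $L^2_0(X)$ is tempered for $H$, and every $\tau<1$ is admissible.

In this section $\Gamma=\mathrm{SL}(3,\mathbb Z)$. We fix $A\ge325$ and consider $Q=Q_0\circ g$ with $g\in G$ and $\|g\|\le A$. Every nondegenerate indefinite ternary form is proportional to such a form, for some $A$.

For $N\ge2$, let $M(N,\eta)$ be the largest number of elements $\gamma\in\Gamma$ with $\|\gamma\|\le N$ whose forms $Q\circ\gamma$ all lie within $\eta$ of one another.

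**Lemma 5.1.** (i) *Suppose that $\eta N^{10}$ is sufficiently small. Then either $M(N,\eta)\ll N^{1/2}$, or there are an integral form $Q'\ne0$ and a real $t$ with*
$$\|Q'\|\ll N^{10},\qquad\|Q'-tQ\|\ll\eta N^8.$$

(ii) *Suppose that the coefficients of $Q$ are algebraic and span a $\mathbb Q$-space of dimension $d\ge2$. If $\eta N^{2d-2+\varepsilon}$ is sufficiently small in terms of $Q$ and $\varepsilon$, then $M(N,\eta)\ll N^{1/2}$. If moreover $Q$ has no nontrivial rational zero, then $M(N,\eta)\ll\log N$.*

*Proof.* Let $\gamma_1,\dots,\gamma_M$ be elements as in the definition. Let $P$ range over the six-dimensional space of forms. The coefficients of $P\circ\gamma_i-P\circ\gamma_1$ are integral linear functionals of $P$. They have norm $O(N^2)$, and they are $O(\eta)$ at $Q$. Let $W$ be their common kernel. Choose independent ones $\lambda_1,\dots,\lambda_c$ defining $W$, and put $\Omega=\lambda_1\wedge\dots\wedge\lambda_c$. Contracting $\Omega$ with $Q$ gives
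$$\|\Omega\|\operatorname{dist}(Q,W)\ll\eta N^{2c-2},\qquad1\le\|\Omega\|\ll N^{2c}.$$
In case (i), $W$ therefore contains a nondegenerate indefinite form $Q_1$ close to $Q$. If $c=5$, the vector of minors of $\lambda_1,\dots,\lambda_5$ is the required $Q'$.

Suppose that $\dim W\ge2$. The subgroup of $\Gamma$ fixing $W$ pointwise contains every $\gamma_i\gamma_1^{-1}$. It is discrete in $\mathrm{SO}(Q_1)$. It is not Zariski dense there, because $\mathrm{SO}(Q_1)^\circ$ fixes only the multiples of $Q_1$. Intersect it with $\mathrm{SO}(Q_1)^\circ$ and with the principal congruence subgroup of level $3$. The result has bounded index and is a torsion-free elementary Fuchsian group, hence cyclic. So the $\gamma_i$ lie in $O(1)$ sets of the form $\{\delta^n\gamma_j:n\in\mathbb Z\}$. We may assume $\delta\ne1$.

If $\delta$ is hyperbolic, its trace is an integer greater than $3$. Then $2^{|n|}\le\|\delta^n\|\ll N^3$, and $M\ll\log N$. If $\delta$ is unipotent, then $(\delta-1)^2\ne0$. Some entry of $\delta^n\gamma_j$ is then a quadratic polynomial in $n$ whose leading coefficient has absolute value at least $\frac12$. Hence $M\ll N^{1/2}$.

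In case (ii), Schmidt's theorem [Sc70] says that a nonzero integral combination of the coefficients of $Q$, of height $h$, is $\gg h^{1-d-\varepsilon}$. So all our functionals vanish at $Q$. As $W$ is rational and $Q$ is not proportional to a rational form, $\dim W\ge2$. The preceding argument applies with $Q_1=Q$. If $\delta$ is unipotent, the image of $(\delta-1)^2$ is a rational isotropic line of $Q$. ∎

**Lemma 5.2.** *Let $L\ge1$ and $1\le S\le T$. There is a set $I\subset[0,1]$ of measure $1-O(L^{-1/2})$ such that, for every $f\in\mathcal C_3(\Lambda)$ of mean zero and every $0<\rho\le1$,*
$$\int_I|A_{T/S}f(a_Su_sg\Gamma)|^{20}ds\ll(\Lambda T)^\varepsilon\Lambda^5\Big(\frac{M(CLS,CL^2\rho)}S+\frac{L^4S}{T\sqrt{\Lambda\rho}}\Big).\tag{5.1}$$

*Proof.* Let $I$ be the set of $s$ for which the successive minima $m_1\le m_2\le m_3$ of $a_Su_sg\mathbb Z^3$ lie in $[1/L,L]$. For a nonzero $v$ in $\mathbb Z^3$ or $\wedge^2\mathbb Z^3$, the coordinates of $a_Su_sgv$ are polynomials of degree at most $2$ in $s$. The supremum of its norm on $[0,1]$ is $\gg1$. Under these conditions, [KlMa98, Theorem 5.2] says that $m_1<1/L$ only on a set of measure $O(L^{-1/2})$. The same applies to the dual lattice, which controls $m_3$.

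Let $\mu$ be the image of Lebesgue measure on $I$ under $s\mapsto a_Su_sg\Gamma$. In a reduced basis, an automorphism of bounded norm of a lattice has entries $O(m_j/m_i)$. There are $O((m_3/m_1)^2)$ such automorphisms, so $\mu^*(1)\ll L^4$.

For $y=g_1\Gamma$ we have
$$\mu_y(B(\rho))=\sum_{\gamma\in\Gamma}\big|\{s\in I:a_Su_sg\gamma\in B(\rho)g_1\}\big|.$$
If this is nonzero, we may choose $g_1$ with $\|g_1\|\ll L$. Each $\gamma$ that occurs then satisfies $\|\gamma\|\ll LS$ and $Q\circ\gamma=Q_0\circ g_1+O(L^2\rho)$. If $s$ and $s'$ belong to the same $\gamma$, then $u_{S(s-s')}$ is bounded. Thus $\mu^*(\rho)\ll M(CLS,CL^2\rho)/S$. Now apply Theorem 4.1 with $\tau=1-\varepsilon$. ∎

**Theorem 5.3.** *Let $R$ be sufficiently large in terms of $A$, and let $R^{325}\le T\le R^A$. Suppose that there is no integral form $Q'\neq0$ and no real $t$ with*
$$\|Q'\|\le R^{501},\qquad\|Q'-tQ\|\le R^{550}T^{-2}.$$
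*Then the following hold, with constants depending only on $A$.*

(i) *For every smooth $\phi$ on $X$,*
$$\Big|\int_0^1\phi(a_Tu_sg\Gamma)\,ds-\int_X\phi\Big|\ll\frac{\|\phi\|_{C^4}}R.$$

(ii) *For every $|\xi|\le A$ there are $\gg T/R$ primitive $v\in\mathbb Z^3$ with*
$$|v|\le T,\qquad|Q(v)-\xi|\le1/R.$$

*Proof.* Fix a smooth $w\ge0$ supported in $[-1,1]$ with integral $1$, and put $f=w\otimes(\phi-\int\phi)$. Then
$$A_{T/S}f(a_Su_sg\Gamma)=\int w(r)\,\phi(a_Tu_{s+r/S}\,g\Gamma)\,dr-\int_X\phi.\tag{5.2}$$

(i) Normalize $\|\phi\|_{C^4}=1$, and take
$$\Lambda=1,\qquad L=R^2,\qquad S=R^{43},\qquad\rho=R^{143}T^{-2}.$$
Lemma 5.1(i) applies with $N\asymp R^{45}$ and $\eta\asymp R^{147}T^{-2}$. Its second alternative is excluded by hypothesis, so $M\ll R^{22.5}$. The right side of (5.1) is then $O(T^\varepsilon R^{-20.5})$. The complement of $I$ has measure $O(1/R)$. Integrating (5.2) over $[0,1]$ proves (i).

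(ii) Choose a bounded open set $\mathcal U\subset G$ with two properties: the third coordinate of $g'e_1$ exceeds $1$ for $g'\in\mathcal U$, and $Q_0(g'e_1)$ takes every value in $[-A-1,A+1]$ on $\mathcal U$. Choose nonnegative smooth functions of compact support as follows:

- $\chi$ on $X$, equal to $1$ on $\mathcal U\Gamma$;
- $\varphi$ on $\{y\in\mathbb R^3:y_3>\frac12\}$, equal to $1$ on $\mathcal Ue_1$;
- $\omega$ on $(-1,1)$, equal to $1$ near $0$.

For a lattice $x\in X$ put
$$\phi(x)=\chi(x)\sum_{y\in x\ \mathrm{primitive}}\varphi(y)\,\omega\big(R(Q_0(y)-\xi)\big).$$
Since $g'\mapsto Q_0(g'e_1)$ is a submersion, $\int\phi\gg1/R$. Since $H$ preserves $Q_0$, the function $f$ is a bounded multiple of an element of $\mathcal C_3(R)$.

Take $L$ constant and so large that $|I|\ge\frac12$, and take
$$\Lambda=R,\qquad S=R^{50.01},\qquad\rho=R^{49.01}S^2T^{-2}.\tag{5.3}$$
Then $\rho S^{10}\le R^{-0.87}$ and $\rho S^8=R^{549.11}T^{-2}$. Lemma 5.1(i) and the hypothesis give $M\ll S^{1/2}$. So the right side of (5.1) is $O(T^\varepsilon R^{-20.005})$, which is $o(R^{-20})$. By (5.2) and the positivity of $\phi$,
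$$\int_{-1}^2\phi(a_Tu_sg\Gamma)\,ds\gg1/R.$$

Every $v\in\mathbb Z^3$ that contributes to this integral is primitive and satisfies $|v|\ll T$ and $|Q(v)-\xi|\le1/R$. It also satisfies $(gv)_3>T/2$. Hence the first coordinate of $a_Tu_sgv$ is a quadratic polynomial in $s$ with leading coefficient at least $T^2/4$, and $v$ contributes $O(1/T)$. There are therefore $\gg T/R$ such vectors. The argument tolerates constant factors in $T$, so we can arrange that $|v|\le T$. ∎

**Corollary 5.4.** *Let $Q$ be a nondegenerate indefinite ternary form with real algebraic coefficients, not proportional to a rational form. Let $\xi\in\mathbb R$ and $\kappa=1/325$. For all large $T$ there are $\gg T^{1-\kappa}$ primitive $v\in\mathbb Z^3$ with*
$$|v|\le T,\qquad|Q(v)-\xi|\le T^{-\kappa}.$$
*If $Q$ has no nontrivial rational zero, and its coefficients span a $\mathbb Q$-space of dimension $d$, one may take*
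$$\kappa=\frac1{25(d+1)}\ge\frac1{175}.$$

*Proof.* Rescale $Q$ by an algebraic number so that $Q=Q_0\circ g$, and let $R$ be a suitable constant multiple of $T^\kappa$. Repeat the proof of Theorem 5.3(ii), using Lemma 5.1(ii) in place of Lemma 5.1(i). For $\kappa=1/325$ the parameters (5.3) work, because $d\le6$.

In the second case take $S=R^{25.01}$, and again $\rho=R^{49.01}S^2T^{-2}$. Then
$$\rho S^{2d-2}\asymp R^{0.02d-0.99}\le R^{-0.87},$$
so $M\ll\log S$. The right side of (5.1) is again $o(R^{-20})$. ∎

*Remark 5.5.* (a) For $x^2+y^2-\sqrt2\,z^2$ this gives $\kappa=1/75$. The threshold for $T$ in the corollary is ineffective, because of Schmidt's theorem.

(b) Theorem 5.3 should be compared with the main theorems of [LMWY25]. Those have unspecified exponents, but they need no upper bound on $T$, and they also give asymptotic counts in fixed intervals.

## 6. Applications to automorphic forms

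We keep $G=\mathrm{SL}(3,\mathbb R)$ and $H$, and again allow $\Gamma$ to be any lattice.

*The continued spherical vector.* By a *flag* we mean a pair $(y,z)$ of nonzero vectors with $y^tJz=0$. The group $G$ acts on flags by $(y,z)\mapsto(gy,J(g^t)^{-1}Jz)$. In particular $h\in H$ acts by $(hy,hz)$.

A unitary spherical principal series $\pi$ acts on functions on flags satisfying
$$v(cy,c'z)=|c|^{2\nu_1}|c'|^{2\nu_2}v(y,z),\qquad\operatorname{Re}\nu_1=\operatorname{Re}\nu_2=-\tfrac12.$$
Norms of such functions are taken on the compact manifold of unit flags. The spherical vector is $v_0=|y|^{2\nu_1}|z|^{2\nu_2}$. Constants may now depend on $\pi$.

The matrix $Z_0=\frac12(J-\frac13)$ is symmetric, lies in $\mathfrak r$, and has eigenvalues $\frac13,\frac13,-\frac23$. For $|t|<\pi/2$ the holomorphic extension $v_t=\pi(\exp itZ_0)v_0$ is given by
$$v_t=e^{it(\nu_1-\nu_2)/3}\big(\cos t\,|y|^2-i\sin t\,Q_0(y)\big)^{\nu_1}\big(\cos t\,|z|^2+i\sin t\,Q_0(z)\big)^{\nu_2}.$$
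Up to the action of $\mathrm{SO}(3)$, these are the vectors studied in [KrSt04, §9]. The limits $t\to\pm\pi/2$ correspond to the two classes of extreme points. Put
$$\eta=\cos t,\qquad m(y)=|Q_0(y)|+\eta|y|^2 .$$
Then $|v_t|\asymp(m(y)m(z))^{-1/2}$.

Using $K_H$, any unit flag can be brought to a position with $y_2=0$ and $|y_1|\ge|y_3|$. In this position $y_1z_3+y_3z_1=0$, and so
$$|z_3|\le|y_3/y_1|\asymp|Q_0(y)|,\qquad Q_0(z)=z_2^2+O(|Q_0(y)|).\tag{6.1}$$
Hence the unit flags with $m(y),m(z)\ll\eta$ have measure $\gg\eta^{3/2}$. It follows that
$$\|v_t\|^2\gg\eta^{-1/2}.\tag{6.2}$$

We next write $v_t$ as an integral of uniformly smooth vectors over the ball
$$B=\{h\in H:\|h\|\le2\eta^{-1/2}\}.$$
Note that $\|h^{-1}\|=\|h\|$ on $H$. Consequently $|hy|^2\gg m(y)$ for all $h\in B$ and all $y$. Given a flag, put
$$\Delta(h)=\frac{|hy|^2\,|hz|^2}{m(y)\,m(z)}.$$

**Lemma 6.1.** *For each flag there is a $b\in H$ with $\|b\|\le\eta^{-1/2}$ such that*
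$$\Delta(b)\ll1,\qquad\|hb^{-1}\|\ll\Delta(h)\quad(h\in B).$$

*Proof.* By symmetry we may take a unit flag with $m(y)\le m(z)$, in the position (6.1). Let $T=\max(1,m(y)^{-1/2})$ and $b=a_T^{-1}$. Then (6.1) gives $|by|^2\ll m(y)$ and $|bz|^2\ll T^{-2}+z_2^2\ll m(z)$. Thus $\Delta(b)\ll1$.

Let $h\in B$ and put $h_1=hb^{-1}$. The vectors $\tilde y=by/m(y)^{1/2}$ and $\tilde z=bz/m(z)^{1/2}$ are bounded, and their images under $h_1$ are $O(\Delta(h)^{1/2})$. We also use the fact that $H$ respects the product $J(y\times z)$.

Suppose $|Q_0(y)|>\eta$. Then $\tilde y$ and $\tilde z$ are $Q_0$-orthogonal, with $|Q_0(\tilde y)|\asymp|Q_0(\tilde z)|\asymp1$. Together with their product they form a bounded basis whose determinant has absolute value $\asymp1$. Hence $\|h_1\|\ll\Delta(h)$.

Suppose $|Q_0(y)|\le\eta$. Then $T\asymp\eta^{-1/2}$, so $h_1e_3=he_3/T$ is bounded. The vector $\tilde y$ lies in the span of $e_1,e_3$, and its first coordinate has absolute value $\asymp1$. The same argument applies to the pair $\tilde y,e_3$. ∎

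**Lemma 6.2.** *For each $n$ there are vectors $w_h$, $h\in B$, bounded in $C^n$ uniformly in $h$ and $t$, such that $w_{hk}=w_h$ for $k\in K_H$ and*
$$v_t=\int_B\pi(h)^{-1}w_h\,dh.$$

*Proof.* Let $N=2n+2$, and define
$$W(y,z)=\int_B(|h'y|\,|h'z|)^{-2N}dh',\qquad w_h(y,z)=(|y|\,|z|)^{-2N}\,\frac{v_t}{W}(h^{-1}y,h^{-1}z).$$
The integral formula and the invariance under $K_H$ are clear. It remains to bound derivatives at a unit flag $(y,z)$.

Apply Lemma 6.1 to the flag $(y',z')=(h^{-1}y,h^{-1}z)$, and put
$$\Delta_0=\Delta(h)=(m(y')m(z'))^{-1}.$$
Both $m(y')$ and $m(z')$ are $O(1)$, so both are $\gg1/\Delta_0$.

The function $v_t\circ h^{-1}$ is a product of powers of two quadratic forms with bounded coefficients. At our point these forms have absolute values $\asymp m(y')$ and $\asymp m(z')$. So its derivatives of order $j$ are $O(\Delta_0^{1/2+j})$.

The integrand of $W(y',z')$ is $(\Delta_0/\Delta(h'))^N$. Integrating over $h'$ near $b$ gives $W(y',z')\gg\Delta_0^N$. Each derivative of the integrand with respect to $(y,z)$ costs a factor
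$$\ll\frac{\|h'h^{-1}\|}{\min(|h'y'|,|h'z'|)}\ll\Delta(h')\,\Delta_0^{3/2}.$$
For $j\le n$ we have $\int_B\Delta(h')^{j-N}dh'\ll\int_H\|h'\|^{-2}dh'<\infty$. Hence the derivatives of order $j$ of $W\circ h^{-1}$ are $O(\Delta_0^{N+3j/2})$. Those of $w_h$ are therefore $O(\Delta_0^{1/2+3j/2-N})=O(1)$. ∎

*Estimates on Maaß forms.* Let $v\mapsto\theta_v$ be an isometric embedding of $\pi$ in $L^2(X)$, with $\theta_{\pi(g)v}=\theta_v\circ g^{-1}$. Assume that $\|\theta_v\|_\infty\ll\|v\|_{C^n}$ for some $n$. This holds if $\Gamma$ is cocompact or the embedding is cuspidal.

**Theorem 6.3.** *For $2\le q\le\infty$ and $|t|<\pi/2$,*
$$\|\theta_{v_t}\|_q\ll\eta^{-\varepsilon}\big(\eta^{-1/4}+\eta^{-1/2+5/q}\big).$$
*In particular,*
$$\|v_t\|\le\|\theta_{v_t}\|_{20}\ll\eta^{-\varepsilon}\|v_t\|.$$

*Proof.* Lemma 6.2 and the Cartan decomposition of $H$ give
$$\theta_{v_t}(x)=\int_B\theta_{w_h}(hx)\,dh=\int_1^{2\eta^{-1/2}}\int_{K_H}\phi_T(a_Tkx)\,dk\,dT,$$
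where $\|\phi_T\|_{C^3}\ll1$ uniformly in $T$ and $t$. So $\|\theta_{v_t}\|_\infty\ll\eta^{-1/2}$.

On a small arc of $K_H$ about the identity we can write $k=b(r)u_r$, where $r$ is a coordinate and $b(r)\in\exp(\mathbb RF)\exp(\mathbb RD)$. The elements $a_Tb(r)a_T^{-1}$ and their $r$-derivatives are bounded uniformly in $T$. By a partition of unity, the inner integral is therefore a sum of $O(1)$ terms $(A_Tf)(k_ix)$, with $k_i\in K_H$ and $\|f\|_{C^3}\ll1$.

Holomorphy gives $\partial_t\theta_{v_t}=-iZ_0\theta_{v_t}$, and $Z_0$ lies in $\mathfrak r$. Theorem 3.1(i) yields
$$\|\partial_t\theta_{v_t}\|_{20}\ll\int_1^{2\eta^{-1/2}}T^{3/2+\varepsilon}\,dT\ll\eta^{-5/4-\varepsilon}.$$
Integrating from $0$ to $t$ gives $\|\theta_{v_t}\|_{20}\ll\eta^{-1/4-\varepsilon}$. The other values of $q$ follow from Hölder's inequality, and the last assertion follows from (6.2). ∎

*Triple products.* Let $\Gamma$ be cocompact. Expand $\theta_{v_0}^2=\sum c_i\psi_i$ in an orthonormal basis of Maaß forms, and let $v_t^i$ be the continued spherical vector attached to $\psi_i$. The identity [KrSt04, (9.4)] reads $\|\theta_{v_t}\|_4^4=\sum|c_i|^2\|v_t^i\|^2$. Together with Theorem 6.3 and (6.2), it gives the following.

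**Corollary 6.4.** *For $|t|<\pi/2$,*
$$\eta^{-1}\ll\sum_i|c_i|^2\,\|v_t^i\|^2\ll\eta^{-1-\varepsilon}.$$

*Remark 6.5.* (a) The corresponding upper bound behind [KrSt04, Theorem 9.11] is $\eta^{-12}$.

(b) Lemma 9.5 of [KrSt04] states that $\|v_t\|^2\asymp\eta^{-1}$. The integration in $x$ is dropped near the end of that computation. The correct exponent is $-1/2$, as (6.2) and Theorem 6.3 show; see also [KrOp08].

(c) The exponent $20$ is sharp in the mean value theorem. We have not proved that the term $\eta^{-1/2+5/q}$ is attained by an individual Maaß form.

*Invariant Sobolev norms.* Let $S_n$ be the $n$-th Sobolev norm of $\pi$, and let $S_n^G$ be the largest $G$-invariant seminorm below it. Conjecture C of [KrSt04] asserts in particular that $S_n^G(v_t)\ll\|v_t\|$.

**Theorem 6.6.** *For every unitary spherical principal series of $\mathrm{SL}(3,\mathbb R)$ and every $n\ge2$,*
$$S_n^G(v_t)\gg\frac{\|v_t\|^2}{\log(2/\eta)}\gg\frac{\eta^{-1/4}}{\log(2/\eta)}\,\|v_t\|.$$
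*Hence Conjecture C is false.*

*Proof.* We claim that $\|\pi(g)v_t\|_{L^1}\ll\log(2/\eta)$, uniformly in $g\in G$. Granting this, the invariant seminorm $w\mapsto\sup_g|\langle w,\pi(g)v_t\rangle|$ is $O(\log(2/\eta)S_n(w))$, by Sobolev embedding on the three-dimensional flag manifold. It is therefore $O(\log(2/\eta)S_n^G(w))$. Taking $w=v_t$ and using (6.2) proves the theorem.

For the claim, by the Cauchy–Schwarz inequality it suffices to bound
$$\int_{S^2}\frac{dy}{m(g^{-1}y)}=\int_{S^2}\frac{dy}{m(y)\,|gy|}.$$
The equality holds because the integral over $S^2$ of a function homogeneous of degree $-3$ is $G$-invariant. For the same reason $\int|gy|^{-3}dy$ is constant. So the region $|Q_0|\ge\frac12$ contributes $O(1)$.

The rest of the sphere is foliated by circles on which $Q_0=c$, with $|c|<\frac12$. Parametrize such a circle by arc length as $y(s)$; then $|\det(y,y',y'')|\asymp1$. The curve $\tilde y=gy/|gy|$ is a spherical ellipse. Its geodesic curvature $\kappa$ satisfies
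$$\kappa\,|\tilde y'|^3=|\det(\tilde y,\tilde y',\tilde y'')|\asymp|gy|^{-3}.$$
A convex spherical curve has length and total geodesic curvature at most $2\pi$. By Hölder's inequality,
$$\int|gy|^{-1}ds\asymp\int\kappa^{1/3}|\tilde y'|\,ds\le2\pi.$$
The remaining region thus contributes $\ll\int_{-1/2}^{1/2}(|c|+\eta)^{-1}dc\ll\log(2/\eta)$. ∎
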